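\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RRR}{\mathbb R}
\newcommand{\VV}{\mathcal V}
\newcommand{\GG}{\mathcal G}
\newcommand{\vphi}{\varphi}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{The problem of minimal volume growth\\ for manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how slowly the volume of balls can grow in a complete simply connected Riemannian manifold without conjugate points. In every dimension, and with no assumption on curvature or symmetry, the ratio of the volume of a ball to that of the Euclidean ball of the same radius has a limit in $[1,\infty]$. The limit equals $1$ only for Euclidean space. The lower bound and its equality case were known for universal covers of closed manifolds (Croke) and for surfaces (Bangert and Emmerich). Following an idea from the problem of optimal camouflaging, we use Santal\'o's formula to replace the geodesic flow with a problem of optimal mass transfer. Its solution gives a monotonicity formula that does not involve curvature.
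\end{abstract}

\section{Introduction}

\subsection{Preliminary notes}

A mirage over a hot road, the bright pattern on the bottom of a pool and the double image of a quasar have a common cause. In an inhomogeneous medium light tends to focus, and it reaches the observer along several paths. There are also media in which this never happens, so that any two points are joined by exactly one ray. In geometric language these are the complete simply connected Riemannian manifolds without conjugate points. Spaces of nonpositive curvature are the familiar examples, but regions of positive curvature may occur as well \cite{Gul}.

Since rays in such a space never meet again, one expects it to be at least as spacious as Euclidean space, and strictly more so unless it is flat. Several rigidity theorems support this. Tori without conjugate points are flat, by Hopf \cite{Hopf} in dimension two and by Burago and Ivanov \cite{BI} in general. A metric on $\RRR^n$ without conjugate points is flat if it is Euclidean outside a compact set \cite{GG,Cr91}, or if it approaches the Euclidean metric, together with its derivatives, fast enough \cite{GMT}.

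The direct way to express this expectation is to compare volumes of large balls. In 1992 Croke \cite{Cr92} proved the sharp comparison for universal covers of closed manifolds. Bangert and Emmerich \cite{BE} removed the assumption of a compact quotient in dimension two, building on Hopf's method, which depends on the Gauss--Bonnet theorem. To our knowledge the problem has remained open in every dimension $n\ge3$; see the account in the introduction of \cite{GMT}. Here we solve it in all dimensions.

The method comes from the work of Plakhov and Roshchina \cite{PR} on the visibility of mirror bodies. They replace the billiard by a transport plan of which only the marginals are known, relate the volume to the lengths of trajectories by Santal\'o's formula, and treat the resulting constraint with a Lagrange multiplier. We do the same on each sphere about a fixed point, and the marginal distribution of angles is the one that appears in \cite{PR}. Santal\'o's formula has long been a basic tool in curvature-free volume estimates, notably in Croke's papers \cite{Cr80,Cr09}. Linear relaxations of the measure on chords were also used by Kloeckner and Kuperberg \cite{KK} in the isoperimetric problem.

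Sections~\ref{sec:maths} and~\ref{sec:results} fix the notation and state the results. Section~\ref{sec:mono} solves the transport problem and derives the monotonicity formula. The main theorem is proved in Section~\ref{sec:main}, and a comparison of balls of finite radii in Section~\ref{sec:comp}. Computations with two explicit functions are left to the Appendix.

\subsection{Mathematical formulation}\label{sec:maths}

Throughout, $(M,g)$ is a smooth complete connected Riemannian manifold without boundary, of dimension $n\ge2$, and $m=n-1$. Its injectivity radius is $\inj M$, so every geodesic segment of length at most $\inj M$ is a shortest path. The manifold is simply connected and has no conjugate points if and only if $\inj M=\infty$.

We write $s_k$ for the area of the unit $k$-sphere and $b_k$ for the volume of the unit $k$-ball, so that $s_{k-1}=kb_k$. We also put $z_+=\max\{z,0\}$. Fix $p\in M$, let $\rho=\dist(p,\cdot)$, and let $B_r=B(p,r)=\{\rho<r\}$ and $S_r=\{\rho=r\}$. Volume, area and Lebesgue measure on the line are all denoted by $|\cdot|$. The \emph{normalized volume} of a ball is
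\[
\VV(r)=\VV(p,r):=\frac{|B_r|}{b_nr^n}.
\]
For $0<r<\inj M$ define the \emph{area radius} $a(r)$ by $|S_r|=s_m\,a(r)^m$. It is smooth and positive, $a(r)/r\to1$ as $r\to0$, and
\begin{equation}\label{Va}
\VV(r)=\frac n{r^n}\int_0^r a(t)^m\,dt .
\end{equation}

We shall measure the growth of $M$ by one more quantity. Put
\[
\Psi(y)=1-m\int_0^1u^{m-1}\sqrt{\big(1-u^2/y^2\big)_+}\;du\quad(y>0),
\qquad I=\frac{\pi m}{2n}.
\]
The function $\Psi$ is positive and nonincreasing, and its integral is $I$ (Lemma~\ref{l:kernels}). For $0<R\le\frac12\inj M$, where $R=\infty$ is allowed, define
\begin{equation}\label{Phi}
\Phi_R(c)=\frac1{Ic}\int_0^R\Psi\Big(\frac{a(r)}c\Big)\,dr,\qquad c>0 .
\end{equation}
In Euclidean space $a(r)=r$ and $\Phi_\infty\equiv1$. Larger spheres give smaller values of $\Phi_R$.

\subsection{Results}\label{sec:results}

The problem is to find the least possible value of $\liminf_{r\to\infty}\VV(r)$ among manifolds with $\inj M=\infty$, and to describe the minimizers. In our notation the two known cases read as follows.

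\begin{theorem}[Croke \cite{Cr92}]\label{t:croke}
If $M$ is the universal cover of a closed manifold without conjugate points, then $\liminf_{r\to\infty}\VV(r)\ge1$, with equality if and only if $M$ is flat.
\end{theorem}

\begin{theorem}[Bangert and Emmerich \cite{BE}]\label{t:BE}
The same holds for every complete simply connected surface without conjugate points.
\end{theorem}

For a general $M$ with $\inj M=\infty$, Croke's estimate \cite{Cr80} bounds $\VV(r)$ below by a positive constant depending on $n$, but this constant is less than $1$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $M$ be a complete simply connected Riemannian manifold without conjugate points, of any dimension $n\ge2$.

{\rm(a)} The limit
\[
\theta(M)=\lim_{r\to\infty}\frac{|B(p,r)|}{b_nr^n}
\]
exists in $[1,\infty]$ and does not depend on $p$.

{\rm(b)} $\theta(M)=1$ if and only if $M$ is isometric to $\RRR^n$.

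{\rm(c)} For each $\ve>0$ there is $\delta=\delta(n,\ve)>0$ such that $\theta(M)\le1+\delta$ implies $|\VV(p,r)-1|\le\ve$ for all $p\in M$ and all $r>0$.
\end{theorem}

It is derived from a monotonicity formula.

\begin{theorem}\label{t:mono}
Let $M$ be complete and $0<R\le\frac12\inj M$, possibly $R=\infty$. Then $\Phi_R$ is nonincreasing on $(0,\infty)$, and $\Phi_R(c)\to1$ as $c\to0$.
\end{theorem}

We shall see that $\theta(M)=\big(\lim_{c\to\infty}\Phi_\infty(c)\big)^{-m}$. The formula also gives information at finite radii. In nonpositive curvature $\VV(r)$ is nondecreasing up to the injectivity radius. With a constant factor, a statement of this kind holds without any curvature assumption.

\begin{theorem}\label{t:comp}
There is a constant $C_n$, depending only on $n$, such that for every complete $M$, every $p\in M$ and all finite $0<r\le R\le\frac12\inj M$,
\[
\VV(p,r)\le C_n\,\VV(p,R).
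\]
\end{theorem}

Here are two applications. The first removes the conditions on the rate of decay and on derivatives from the theorem of Guillarmou, Mazzucchelli and Tzou \cite{GMT}.

\begin{corollary}\label{c:AE}
A smooth metric $g$ on $\RRR^n$ without conjugate points such that $g_{ij}(x)\to\delta_{ij}$ as $|x|\to\infty$ is flat.
\end{corollary}

\begin{corollary}\label{c:gap}
Let $M$ be closed, with $\inj M\ge1$ and $|M|\le W$. There is $A=A(n,W)$ such that $A^{-1}r^n\le|B(x,r)|\le Ar^n$ for all $x\in M$ and $0<r\le\operatorname{diam}M$. The first positive Laplace eigenvalue of $M$ is bounded below by a positive constant depending only on $n$ and $W$.
\end{corollary}

\begin{remark}
Every value in $[1,\infty]$ occurs as $\theta(M)$. Take the metric $dr^2+a(r)^2g_{S^m}$ with $a$ convex, $a(r)=r$ near $0$, and $a'(r)\to\alpha\in[1,\infty]$. It has nonpositive curvature, and $\theta=\alpha^m$. On the other hand, $\VV(p,r)<1$ for small $r$ whenever the scalar curvature at $p$ is positive. So the passage to the limit in Theorem~\ref{t:main} is necessary, and one cannot take $C_n=1$ in Theorem~\ref{t:comp}.
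\end{remark}

\begin{remark}
If $\theta(M)<\infty$, Theorem~\ref{t:comp} gives $C_n^{-1}\le\VV(p,r)\le C_n\theta(M)$ for all $p$ and $r$. The rescalings of $M$ therefore have pointed Gromov--Hausdorff limits along subsequences. We do not know whether every such limit at infinity is a metric cone.
\end{remark}

\section{Proof of Theorem \ref{t:mono}}\label{sec:mono}

\subsection{Chords and Santal\'o's formula}

Fix $R\in(0,\infty]$ with $2R\le\inj M$; for $R=\infty$ we have $B_R=M$. A \emph{chord} is a maximal oriented unit speed geodesic in $B_R$, considered up to a shift of time. Let $\GG$ be the set of chords. The ball is not assumed convex.

If $R$ is finite, no chord contains a segment of length $2R$. Indeed, such a segment would be a shortest path, while any two points of $B_R$ are less than $2R$ apart. So for finite and infinite $R$ alike, a chord is a shortest path between any two of its points. It follows that $\rho\to R$ at both ends of each chord $\gamma$, and that
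\begin{equation}\label{time}
\big|\{t:\gamma(t)\in B_L\}\big|\le2L\qquad\text{for every finite }L\le R .
\end{equation}

For $0<r<R$ let $\Sigma_r$ be the set of all unit vectors $v\in T_xM$ with $x\in S_r$. We give it the measure $d\sigma_r=dx\,dv/(2s_mb_m)$, where $dx$ is area on $S_r$ and $dv$ is area on the unit sphere of $T_xM$. Define $\vphi\in[0,\pi/2]$ by $\cos\vphi=|\langle v,\nabla\rho\rangle|$. Along a chord, $|d\rho/dt|=\cos\vphi$. Whatever the metric, the distribution of this angle is known exactly:
\begin{equation}\label{angle}
\int_{\Sigma_r}h(\vphi)\,d\sigma_r=a(r)^m\int_0^{\pi/2}h(\vphi)\,m\sin^{m-1}\vphi\,d\vphi .
\end{equation}

By the coarea formula, $d\sigma_r\,dr$ is a constant multiple of the Liouville measure, so it is preserved by the geodesic flow. \emph{Santal\'o's formula} \cite{San} says that it splits into time along chords and a measure $\mu$ on $\GG$. We normalize $\mu$ so that for all measurable $h\ge0$
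\begin{equation}\label{santalo}
\int_0^R\!\!\int_{\Sigma_r}h\,d\sigma_r\,dr=\frac12\int_\GG\Big(\int h(\dot\gamma(t))\,dt\Big)\,d\mu(\gamma).
\end{equation}
For completeness, here is a construction of $\mu$. Put $w(\dot\gamma(t))=e^{-\rho(\gamma(t))}\big/\int_\gamma e^{-\rho}$; the denominator is finite by \eqref{time}. For $G\subset\GG$ let $\widehat G$ be the set of velocity vectors of the chords in $G$, and set $\mu(G)=2\int_{\widehat G}w\,d\sigma_r\,dr$. Since $w$ has integral $1$ along each chord, \eqref{santalo} follows from Fubini's theorem and the invariance of the Liouville measure.

\subsection{An auxiliary problem of mass transfer}

Suppose that a family of chords of mass $c^m$ has to pass through the sphere $S_r$. The available capacity is the flux measure $\cos\vphi\,d\sigma_r$, whose angular marginal is $a(r)^m\,d(\sin^m\vphi)$. A chord crossing at the angle $\vphi$ spends time $1/\cos\vphi$ per unit of radius. We forget the geodesic equation and look for the cheapest way to place the mass:
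\begin{equation}\label{problem}
\text{minimize }\ \sigma_r(E)\ \text{ over measurable }E\subset\Sigma_r\ \text{ with }\ \int_E\cos\vphi\,d\sigma_r\ge c^m .
\end{equation}
For $c>0$ put
\[
E_c(r)=\{v\in\Sigma_r:\ a(r)\sin\vphi\le c\}.
\]
In a rotationally symmetric metric $a\sin\vphi$ would be Clairaut's integral. By \eqref{angle},
\begin{equation}\label{tau}
\sigma_r(E_c(r))=c^m\,\tau\Big(\frac{a(r)}c\Big),\quad\text{where}\quad
\tau(y)=m\,y^m\int_0^{\arcsin\min\{1,1/y\}}\sin^{m-1}\vphi\,d\vphi .
\end{equation}
In particular, $\sigma_r(\Sigma_r)=\tau(1)a(r)^m$. The next lemma is an instance of the classical bathtub principle.

\begin{lemma}\label{l:transport}
If $E$ is admissible in \eqref{problem}, then $a(r)\ge c$ and $\sigma_r(E)\ge\sigma_r(E_c(r))$. The last inequality is strict unless $E=E_c(r)$ up to a null set.
\end{lemma}

\begin{proof}
The total flux is $a(r)^m$, so $a(r)\ge c$. If $a(r)=c$, both $E$ and $E_c=E_c(r)$ have full measure. Let $a(r)>c$ and $\vphi_0=\arcsin(c/a(r))$. Then $E_c=\{\vphi\le\vphi_0\}$, and its flux is exactly $c^m$. With the multiplier $\lambda=1/\cos\vphi_0$, the constraint gives
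\[
\sigma_r(E)-\sigma_r(E_c)\ge\int_{\Sigma_r}(\mathbf 1_E-\mathbf 1_{E_c})(1-\lambda\cos\vphi)\,d\sigma_r
=\int_{E\triangle E_c}|1-\lambda\cos\vphi|\,d\sigma_r .
\]
The last integrand is positive almost everywhere.
\end{proof}

The following facts about $\tau$ and $\Psi$ are verified in the Appendix.

\begin{lemma}\label{l:kernels}
{\rm(i)} The function $\tau$ is continuous, and smooth away from $y=1$. It equals $\tau(1)y^m$ for $y\le1$. On $[1,\infty)$ it is decreasing and at least $1$, and $\tau(y)=1+O(y^{-2})$. In particular, $\tau(y)\le\tau(1)\min\{1,y^m\}$.

{\rm(ii)} The function $\Psi$ is $C^1$ and nonincreasing, $0<\Psi(y)\le\min\{1,y^{-2}\}$, and
\[
(y\Psi(y))'=1-\tau(y),\qquad\int_0^\infty(1-\tau(y))\,dy=0 .
\]

{\rm(iii)} $\int_0^\infty\Psi(y)\,dy=I$, and $\int_0^\infty\Psi(y)\,y^{i\xi}\,dy\ne0$ for all real $\xi$.
\end{lemma}

\subsection{Estimating the time spent in a ball}

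For $0<q<R$ let $G_q$ be the set of chords on which $\min\rho\le q$. Define
\[
c(q)=\mu(G_q)^{1/m},\qquad T_q(r)=\sigma_r\big(\widehat G_q\cap\Sigma_r\big).
\]
For $r<q$ the set $\widehat G_q$ contains all of $\Sigma_r$, so
\begin{equation}\label{inside}
T_q(r)=\tau(1)\,a(r)^m\qquad(0<r<q).
\end{equation}
Formula \eqref{santalo} and the bound \eqref{time} give
\begin{equation}\label{budget}
\int_0^LT_q(r)\,dr\le L\,c(q)^m\qquad\text{for every finite }L\le R .
\end{equation}
Taking $L=q$ and using \eqref{Va}, \eqref{inside} and $\tau(1)\ge1$, we get
\begin{equation}\label{Vc}
\VV(q)\le n\,\big(c(q)/q\big)^m .
\end{equation}

\begin{lemma}\label{l:family}
{\rm(i)} The function $c(q)$ is positive, finite, nondecreasing and continuous on $(0,R)$. One has $a(r)\ge c(q)$ for $q\le r<R$. In particular, $c(q)\to0$ as $q\to0$.

{\rm(ii)} Fix $q$ and let $c=c(q)$. For almost every $r\in(0,R)$,
\[
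T_q(r)\ge c^m\,\tau\big(a(r)/c\big),
\]
and equality implies that $\widehat G_q\cap\Sigma_r=E_c(r)$ up to a null set.
\end{lemma}

\begin{proof}
Let $q<r_1<r_2<R$. Each chord of $G_q$ crosses the shell $\{r_1<\rho<r_2\}$ at least twice, so the integral of $|d\rho/dt|=\cos\vphi$ over its part in the shell is at least $2(r_2-r_1)$. By \eqref{santalo},
\[
\int_{r_1}^{r_2}\!\!\int_{\widehat G_q\cap\Sigma_r}\cos\vphi\,d\sigma_r\,dr\ge(r_2-r_1)\,c(q)^m .
\]
Thus $c=c(q)$ is finite. By Lebesgue's differentiation theorem, the set $\widehat G_q\cap\Sigma_r$ is admissible in \eqref{problem} for almost every $r\in(q,R)$. Lemma~\ref{l:transport} gives (ii) for these $r$. It also gives $a(r)\ge c$, which extends to all $r\in[q,R)$ by continuity. For $r<q$, claim (ii) holds because $\widehat G_q\cap\Sigma_r=\Sigma_r\supset E_c(r)$.

The function $c(q)$ is nondecreasing by definition and positive by \eqref{Vc}. For continuity it suffices to show that the chords with $\min\rho=q$ form a $\mu$-null set. Each of them is tangent to $S_q$. The unit vectors tangent to $S_q$ form a manifold of dimension $2n-3$. The union of their orbits is a smooth image of a manifold of dimension $2n-2$, so it is a null set in the $(2n-1)$-dimensional unit tangent bundle.
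\end{proof}

\subsection{Finishing the proof of Theorem \ref{t:mono}}

We claim that for every $c>0$ and every finite $L\le R$,
\begin{equation}\label{key}
\int_0^L\tau\Big(\frac{a(r)}c\Big)\,dr\le L .
\end{equation}
Let $c_*=\sup_qc(q)$. If $c<c_*$, then $c=c(q)$ for some $q$ by Lemma~\ref{l:family}(i), and \eqref{key} follows from Lemma~\ref{l:family}(ii) and \eqref{budget}. If $c\ge c_*$, then $\mu(\GG)=c_*^m\le c^m$. In this case \eqref{santalo} and \eqref{time} give $\int_0^L\tau(1)a(r)^m\,dr\le Lc^m$, and \eqref{key} follows from $\tau(y)\le\tau(1)y^m$.

By Lemma~\ref{l:kernels}(ii), for fixed $a>0$,
\[
\frac{\partial}{\partial c}\Big[\frac1c\,\Psi\Big(\frac ac\Big)\Big]=\frac{\tau(a/c)-1}{c^2}.
\]
Since $\tau$ is bounded, we may differentiate \eqref{Phi} under the integral sign over $(0,L)$. By \eqref{key},
\[
\Phi_L'(c)=\frac1{Ic^2}\int_0^L\Big[\tau\Big(\frac{a(r)}c\Big)-1\Big]dr\le0 .
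\]

Next, $\Phi_L(c)=I^{-1}\int_0^{L/c}\Psi\big(a(cy)/c\big)\,dy$. There is $\ve>0$ such that $a(r)\ge\ve r$ on $(0,L]$, so the integrand is at most $\Psi(\ve y)$. It tends to $\Psi(y)$ as $c\to0$. By dominated convergence, $\Phi_L(c)\to1$. This proves the theorem for finite $R$.

If $R=\infty$, the functions $\Phi_L$ increase to $\Phi_\infty$ as $L\to\infty$. Hence $\Phi_\infty$ is nonincreasing and $\Phi_L\le\Phi_\infty\le1$, which gives the limit at $0$. Theorem~\ref{t:mono} is proved.

\section{Notes on Wiener's theorem and proof of Theorem \ref{t:main}}\label{sec:main}

\subsection{Notes on Wiener's theorem}

The function $\Phi_R$ is an average over many scales. To recover a single scale from it we use Wiener's Tauberian theorem \cite[Chapter 9]{Rud}: the translates of a function in $L^1(\RRR)$ whose Fourier transform has no zeros span a dense subspace. The substitution $y=e^x$ turns this into the following statement.

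\begin{proposition}\label{p:wiener}
Let $k\in L^1(0,\infty)$ and $\int_0^\infty k(y)\,y^{i\xi}\,dy\ne0$ for all real $\xi$. Then the functions $y\mapsto k(y/c)$, $c>0$, span a dense subspace of $L^1(0,\infty)$.
\end{proposition}

Let $R\le\frac12\inj M$ be finite or infinite, and put
\[
F(c)=\big|\{r\in(0,R):a(r)\le c\}\big|,\qquad f(c)=F(c)/c .
\]
Since $\Psi\ge\Psi(1)$ on $(0,1]$, Theorem~\ref{t:mono} gives
\begin{equation}\label{fbound}
f(c)\le K_1\Phi_R(c)\le K_1,\qquad K_1=I/\Psi(1).
\end{equation}
Let $H$ be locally absolutely continuous on $(0,\infty)$, with $H(\infty)=0$ and $\int_0^\infty y|H'(y)|\,dy<\infty$. Write $H(x)=-\int_x^\infty H'(y)\,dy$. Then \eqref{fbound} and Fubini's theorem give
\[
\frac1c\int_0^RH\Big(\frac{a(r)}c\Big)\,dr=-\int_0^\infty f(cy)\,yH'(y)\,dy,
\]
and both integrals converge absolutely. By Lemma~\ref{l:kernels} this applies to $H=\Psi$ and to $H=1-\tau$. We obtain
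\begin{gather}
\Phi_R(c)=\int_0^\infty f(cy)\,k(y)\,dy,\qquad k(y):=-\frac{y\Psi'(y)}I\ge0,\label{conv}\\
\int_0^R\Big[1-\tau\Big(\frac{a(r)}c\Big)\Big]dr=c\int_0^\infty f(cy)\,y\tau'(y)\,dy .\label{conv2}
\end{gather}
Integration by parts gives $\int_0^\infty y\tau'(y)\,dy=\int_0^\infty(1-\tau)\,dy=0$ and
\[
\int_0^\infty k(y)\,y^{i\xi}\,dy=\frac{1+i\xi}I\int_0^\infty\Psi(y)\,y^{i\xi}\,dy .
\]
So $k$ has integral $1$ and satisfies the hypothesis of Proposition~\ref{p:wiener}.

\subsection{Estimating the normalized volume}

In the rest of this section $\inj M=\infty$, $R=\infty$ and $\Phi=\Phi_\infty$. Divide \eqref{budget} by $c(q)^m$, subtract $\int_0^L\tau(a/c(q))\,dr$ from both sides and let $L\to\infty$. For $c=c(q)$ this gives
\begin{equation}\label{slack}
\int_0^\infty\Big[\frac{T_q(r)}{c^m}-\tau\Big(\frac{a(r)}c\Big)\Big]dr\le\int_0^\infty\Big[1-\tau\Big(\frac{a(r)}c\Big)\Big]dr .
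\end{equation}
The integrand on the left is nonnegative almost everywhere, by Lemma~\ref{l:family}. It measures how far the geodesics are from the optimal plan.

\begin{lemma}\label{l:seq}
Let $(M_j,p_j)$ be pointed complete $n$-manifolds with $\inj M_j=\infty$, and mark the associated functions with the index $j$. Suppose that there is $\kappa\in[0,1]$ such that $\Phi_j(c)\to\kappa$ for every $c>0$. Then $\VV_j(1)\to\kappa^{-m}$, where $0^{-m}=\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: convergence of $F_j$.} By \eqref{conv}, for every $c>0$,
\[
\int_0^\infty(f_j(y)-\kappa)\,k(y/c)\,dy=c\,(\Phi_j(c)-\kappa)\to0 .
\]
The $f_j$ are uniformly bounded by \eqref{fbound}. Proposition~\ref{p:wiener} therefore gives $\int(f_j-\kappa)h\,dy\to0$ for all $h\in L^1(0,\infty)$. Taking $h(y)=y\mathbf 1_{[\alpha,\beta]}(y)$, we see that the mean of $F_j$ over any interval $[\alpha,\beta]$ tends to $\kappa(\alpha+\beta)/2$. Since the $F_j$ are nondecreasing,
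\begin{equation}\label{Fconv}
F_j(c)\to\kappa c\quad\text{locally uniformly in }c>0 .
\end{equation}

\emph{Step 2: the lower bound.} The set $\{r\in(0,1):a_j(r)>c\}$ has measure at least $(1-F_j(c))_+$. Hence
\[
\VV_j(1)=n\int_0^1a_j(r)^m\,dr\ge nm\int_0^\infty c^{m-1}(1-F_j(c))_+\,dc .
\]
By \eqref{Fconv} and Fatou's lemma,
\[
\liminf_{j\to\infty}\VV_j(1)\ge nm\int_0^\infty c^{m-1}(1-\kappa c)_+\,dc=\kappa^{-m}.
\]
This completes the proof if $\kappa=0$.

\emph{Step 3: the upper bound.} Let $\kappa>0$. We have to exclude that $a_j$ is very large on a small set of radii. Put $c_j=c_j(1)$. By \eqref{Vc} and Step~2, $\liminf c_j>0$. By Lemma~\ref{l:family}(i), $F_j(c)\le1$ for all $c<c_j$, so \eqref{Fconv} gives $\limsup c_j\le1/\kappa$. Pass to a subsequence along which $\VV_j(1)$ tends to its upper limit and $c_j\to\bar c\in(0,1/\kappa]$.

Apply \eqref{slack} with $q=1$. By \eqref{Fconv}, $f_j(c_jy)\to\kappa$ for every $y>0$. By \eqref{conv2} and dominated convergence, the right side of \eqref{slack} tends to $\bar c\,\kappa\int_0^\infty y\tau'(y)\,dy=0$. For $r<1$ and $y=a_j(r)/c_j$, the integrand on the left is, by \eqref{inside} and Lemma~\ref{l:kernels}(i),
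\[
\tau(1)y^m-\tau(y)\ge(y^m-1)_+ .
\]
Therefore $\int_0^1(a_j^m-c_j^m)_+\,dr\to0$.

Fix $\beta>\bar c$. For large $j$ we have $c_j<\beta$, and
\[
\int_{\{r<1:\ a_j>\beta\}}a_j^m\,dr\le\frac1{1-(c_j/\beta)^m}\int_0^1(a_j^m-c_j^m)_+\,dr\to0 .
\]
For the remaining radii, \eqref{Fconv} gives
\[
\int_{\{a_j\le\beta\}}a_j^m\,dr=\beta^mF_j(\beta)-m\int_0^\beta c^{m-1}F_j(c)\,dc\to\frac{\kappa\beta^n}n .
\]
Thus $\limsup\VV_j(1)\le\kappa\beta^n$. Letting $\beta\downarrow\bar c$, we get $\limsup\VV_j(1)\le\kappa\bar c^{\,n}\le\kappa^{-m}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Replacing $g$ with $t^{-2}g$ replaces $a(r)$ with $a(tr)/t$. It therefore replaces $\Phi(c)$ with $\Phi(tc)$ and $\VV(r)$ with $\VV(tr)$.

\medskip
(a) By Theorem~\ref{t:mono}, the limit $\kappa=\lim_{c\to\infty}\Phi(c)$ exists and lies in $[0,1]$. For any $r_j\to\infty$, Lemma~\ref{l:seq} applies to the manifolds $(M,r_j^{-2}g)$ with base point $p$, and gives $\VV(r_j)\to\kappa^{-m}$. So the limit $\theta(M)$ exists and
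\[
\theta(M)=\kappa^{-m}\ge1 .
\]
It is independent of $p$, because $B(p,r)\subset B(p',r+\dist(p,p'))$ for any $p,p'$. We also record that, for every base point,
\begin{equation}\label{pinch}
\theta(M)^{-1/m}\le\Phi(c)\le1\qquad\text{for all }c>0 .
\end{equation}

\medskip
(c) If the claim fails, there are $M_j$ with $\theta(M_j)\to1$, points $p_j$ and radii $r_j$ such that $|\VV_j(p_j,r_j)-1|>\ve$. Rescaling does not change $\theta$, so we may assume $r_j=1$. By \eqref{pinch}, $\Phi_j\to1$. Lemma~\ref{l:seq} then gives $\VV_j(1)\to1$, a contradiction.

\medskip
(b) Clearly $\theta(\RRR^n)=1$. Conversely, let $\theta(M)=1$. By (c), $\VV\equiv1$, so $a(r)=r$ by \eqref{Va}. By Lemma~\ref{l:kernels}(ii), the right side of \eqref{slack} vanishes for every $q$. Hence equality holds in Lemma~\ref{l:family}(ii) for almost every $r$.

Consider the continuous function $J=\rho\sin\vphi$ on the unit tangent bundle, with $J=0$ over $p$. We have just shown that, for each $q>0$, the set $\{J\le c(q)\}$ coincides up to a null set with the flow-invariant set $\widehat G_q$. By Lemma~\ref{l:family}(i) and \eqref{Vc}, $c(q)$ takes every positive value. Using the rational values, we conclude that the time-$t$ map of the geodesic flow preserves $J$ almost everywhere, for each $t$. By continuity, $J$ is constant along every geodesic.

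The function $\rho^2$ is smooth on $M$. For a unit speed geodesic $\gamma$ put $u(t)=\rho(\gamma(t))^2$. Then $J^2=u-\dot u^2/4$, and differentiation gives $\dot u\,(2-\ddot u)=0$. Thus $\Hess(\rho^2)(v,v)=2$ for every unit vector $v$ with $d(\rho^2)(v)\ne0$. Such vectors are dense, so $\Hess(\rho^2)=2g$.

Write $g=dr^2+g_r$ in polar coordinates about $p$. On vectors tangent to $S_r$,
\[
\partial_rg_r=2\Hess\rho=\frac2r\,g_r .
\]
So $r^{-2}g_r$ does not depend on $r$, and it equals its limit at $r=0$, the round metric of $S^m$. Hence $\exp_p$ is an isometry from $\RRR^n$ onto $M$. Theorem~\ref{t:main} is proved.

\section{Proof of Theorem \ref{t:comp} and of the corollaries}\label{sec:comp}

\subsection{Proof of Theorem \ref{t:comp}}

Now $R$ is finite, and $F$, $f$ and $c(q)$ refer to the ball $B_R$. We first reverse the inequality \eqref{fbound}. Choose $\Lambda=\Lambda(n)\ge1$ with $K_1\int_\Lambda^\infty k\,dy\le\frac12$, and split the integral \eqref{conv} at $\Lambda$. For $y\ge\Lambda$, Theorem~\ref{t:mono} and \eqref{fbound} give $f(cy)\le K_1\Phi_R(cy)\le K_1\Phi_R(c)$. Hence
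\[
\Phi_R(c)\le\frac1{Ic}\int_0^\Lambda F(cy)\,|\Psi'(y)|\,dy+\frac12\Phi_R(c)\le\frac{F(\Lambda c)}{Ic}+\frac12\Phi_R(c).
\]
Consequently $\Phi_R(\Lambda c)\le\Phi_R(c)\le K_2f(\Lambda c)$, with $K_2=2\Lambda/I$. Since $c$ is arbitrary, $\Phi_R\le K_2f$ everywhere. Put $K=\max\{1,K_1K_2\}$. Using \eqref{fbound} and the monotonicity of $\Phi_R$ once more, we get
\begin{equation}\label{almost}
f(c'')\le Kf(c')\qquad\text{whenever }0<c'\le c'' .
\end{equation}

If $R<2Kr$, then $\VV(r)\le(2K)^n\VV(R)$, because $B_r\subset B_R$. Suppose that $R\ge2Kr$, and put
\[
c'=\frac{c(r)}2,\qquad c''=\frac R{2Kr}\,c'\ge c' .
\]
By Lemma~\ref{l:family}(i), $F(c')\le r$. Then \eqref{almost} gives $F(c'')\le Krc''/c'=R/2$. So $a>c''$ on at least half of the interval $(0,R)$. By \eqref{Va} and \eqref{Vc},
\[
\VV(R)\ge\frac n2\Big(\frac{c''}R\Big)^m=\frac n{2(4K)^m}\Big(\frac{c(r)}r\Big)^m\ge\frac{\VV(r)}{2(4K)^m}.
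\]
In both cases the theorem holds with $C_n=(4K)^n$.

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{c:AE}]
Given $\ve\in(0,1)$, choose a Euclidean ball outside which the $g$-length of a vector lies between $1-\ve$ and $1+\ve$ times its Euclidean length. Then $g$ is complete, and $\dist(0,x)\ge(1-\ve)|x|-O(1)$. Outside that ball the volume density of $g$ is at most $(1+\ve)^n$. Hence $\theta\le(1+\ve)^n(1-\ve)^{-n}$. Since $\ve$ is arbitrary, Theorem~\ref{t:main} shows that $g$ is flat.
\end{proof}

For the second corollary we need a special case of a theorem of Semmes \cite[Appendix B]{Sem}; see also \cite[Section 6]{HK}.

\begin{proposition}\label{p:semmes}
Let $X$ be a closed connected orientable Riemannian $n$-manifold of diameter $D$, and let $A\ge1$. Suppose that $A^{-1}r^n\le|B(x,r)|\le Ar^n$ for all $x$ and $0<r\le D$, and that all balls of radius at most $D/A$ are contractible. Then there is $P=P(n,A)$ such that every Lipschitz function $u$ with mean zero satisfies $\int_X|u|\le PD\int_X|\nabla u|$.
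\end{proposition}

\begin{proof}[Proof of Corollary \ref{c:gap}]
Since $\VV(x,r)\to1$ as $r\to0$, Theorem~\ref{t:comp} gives
\[
C_n^{-1}\le\VV(x,r)\le C_n\VV(x,\tfrac12)\le2^nC_nW/b_n\qquad(0<r\le\tfrac12).
\]
Let $D=\operatorname{diam}M$. A shortest path of length $D$ contains the centers of at least $D$ disjoint balls of radius $\frac12$, so $D\le2^nC_nW/b_n$. The two-sided volume bound therefore extends to all $r\le D$, with a constant $A(n,W)$ that we may take larger than $D$.

Balls of radius at most $1$ are contractible. If $M$ is orientable, Proposition~\ref{p:semmes} shows that its Cheeger constant is at least $1/(PD)$, and Cheeger's inequality gives $\lambda_1\ge(2PD)^{-2}$. Otherwise we apply this to the orientable double cover. It has injectivity radius at least $1$ and volume at most $2W$, and its spectrum contains that of $M$.
\end{proof}

\section*{Appendix}

We prove Lemma~\ref{l:kernels}.

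(i) Continuity, smoothness away from $1$ and the formula for $y\le1$ are immediate from \eqref{tau}. The substitution $u=y\sin\vphi$ gives
\begin{equation}\label{tau2}
\tau(y)=m\int_0^{\min\{1,y\}}\frac{u^{m-1}\,du}{\sqrt{1-u^2/y^2}} .
\end{equation}
For $y>1$ this expression decreases in $y$ and lies between $1$ and $(1-y^{-2})^{-1/2}$.

(ii) Put $\psi(y)=1-\sqrt{(1-y^{-2})_+}$. This function is nonincreasing, and $0<\psi(y)\le\min\{1,y^{-2}\}$. Since
\begin{equation}\label{avg}
\Psi(y)=m\int_0^1u^{m-1}\,\psi(y/u)\,du,
\end{equation}
the same is true of $\Psi$. Integrating \eqref{tau2} and changing the order of integration, we find
\[
\int_0^y\tau(x)\,dx=m\int_0^1u^{m-1}\sqrt{(y^2-u^2)_+}\;du=y-y\Psi(y).
\]
Thus $\Psi$ is $C^1$ and $(y\Psi)'=1-\tau$. The integral of $1-\tau$ vanishes because $y\Psi(y)\to0$ at both $0$ and $\infty$.

(iii) Let $s=1+i\xi$. Integrate by parts and substitute $z=\sqrt{1-y^{-2}}$:
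\[
s\int_0^\infty\psi(y)\,y^{s-1}dy=-\int_1^\infty y^s\psi'(y)\,dy=\int_0^1(1-z^2)^{-s/2}dz
=\frac{\sqrt\pi\;\Gamma\big(1-\frac s2\big)}{2\,\Gamma\big(\frac{3-s}2\big)} .
\]
By \eqref{avg} and Fubini's theorem,
\[
\int_0^\infty\Psi(y)\,y^{s-1}dy=\frac m{s(m+s)}\cdot\frac{\sqrt\pi\;\Gamma\big(1-\frac s2\big)}{2\,\Gamma\big(\frac{3-s}2\big)} .
\]
Both arguments of the gamma function have positive real part, so the right side is finite and nonzero. At $s=1$ it equals $\pi m/(2n)=I$.

\end{document}
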